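# Communication Complexity of Operator Splitting via Random Rotations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Splitting methods solve $0\in Ax+Bx$ by passing vectors between the two operators. The known lower bounds for such methods restrict the form of the algorithm, and so leave open whether some other exchange of information is cheaper. We prove lower bounds for arbitrary randomized communication protocols. For standard operator classes in sufficiently high dimension $d$, accuracy $\varepsilon$ costs $\Theta\big(d\log(1/\varepsilon)/(1-\rho)\big)$ bits, where $\rho$ is the contraction factor of optimally tuned Peaceman–Rachford splitting. For a sum of two smooth strongly convex functions this is $\Theta(d\sqrt\kappa\log(1/\varepsilon))$ bits, even when both are quadratic. Improving the factor $\rho$ per pair of messages requires communication quadratic in $d$. We also determine the bit complexity of the three-operator problems solved by Davis–Yin splitting.

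## 1. Introduction

Consider the monotone inclusion problem

$$\underset{x\in\mathbb R^d}{\text{find}}\quad 0\in Ax+Bx .$$

Peaceman–Rachford splitting (PRS) [11] solves it by iterating $R_BR_A$, where

$$R_A=2(I+\alpha A)^{-1}-I$$

is the reflected resolvent with stepsize $\alpha>0$. Davis–Yin splitting (DYS) [3] accommodates a third, cocoercive operator. These methods keep the operators apart: each is processed on its own, and only vectors travel between them.

The scaled relative graph (SRG) [16] reduces the contraction factor of such a method to a maximum modulus in the complex plane. Lee, Yi, and Ryu [9] carried this out for DYS and asked for sharper factors and optimal parameters. Behind those questions lies a more basic one. Do the factors describe particular iterations, or do they describe the unavoidable cost of keeping the operators apart?

We show that they describe the unavoidable cost. We give each operator to a player with unlimited computing power and let the players send any messages they like. This permits sketches, preconditioners, compressed Hessians, and arbitrary codes. In high dimension, none of these saves more than a constant factor over a quantized splitting method.

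### 1.1. Prior works

Sharp contraction factors for Douglas–Rachford and Peaceman–Rachford splitting are due to Giselsson and Boyd [5], Giselsson [4], and Ryu, Taylor, Bergeling, and Giselsson [17]. Briceño-Arias and Roldán [2] improved them by shifting curvature between the two functions. Factors for DYS appear in [3, 9, 23]. All of these results concern specified iterations.

Lower bounds that grow with the condition number $\kappa$ follow the oracle approach of Nemirovski and Yudin [13]. They include the bounds for gradient and proximal oracles in [22], for networks in [18], and for finite sums of monotone operators in [24]. The closest work is that of Arjevani and Shamir [1], who showed that $\Omega(\sqrt\kappa\log(1/\varepsilon))$ communication rounds are necessary when the iterates obey a span condition. Without that condition, their bound covers a single round.

Tsitsiklis and Luo [20] introduced the unrestricted model. Their lower bound and that of Korhonen and Alistarh [8] are, for two players, of order $d\log(1/\varepsilon)$, the cost of writing down the answer. Vempala, Wang, and Woodruff [21] proved bounds quadratic in $d$ for solving linear systems exactly. We know of no earlier unrestricted lower bound that multiplies $d$ by a power of $\kappa$.

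Our proof adapts two ideas from communication complexity. The induction over rounds is modeled on pointer chasing [14]. The potential argument of Section 2.3 is modeled on the density-restoring step of lifting theorems [15, 6]. Concentration of measure was used in communication lower bounds in [7]. Our upper bound uses error feedback [19], which is known to preserve accelerated rates of gradient methods under quantization [10].

### 1.2. Contribution and organization

Section 2 contains the main technical result, a lower bound for a linear equation involving two random rotations. Section 3 derives the bit complexity and round complexity of two-operator problems, and the bit complexity of the three-operator problems studied in [9]. Section 4 gives a consequence for least squares with limited memory.

### 1.3. Preliminaries

Write $P_W$ for the orthogonal projection onto a subspace $W$. Logarithms are natural, and the constants in $O(\cdot)$ and $\Theta(\cdot)$ are absolute.

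**Operator classes.** Let $\mathcal M$ be the class of maximal monotone operators on $\mathbb R^d$. Let $\mathcal M_\mu$ be its $\mu$-strongly monotone members, and let $\mathcal L_L$ be the $L$-Lipschitz operators. Write $(\Delta x,\Delta a)$ for a difference of two points of a graph. The class $\mathcal D_{\mu,L}\subset\mathcal M$ is defined by

$$\langle \Delta a-\mu\Delta x,\;L\Delta x-\Delta a\rangle\ge0 .$$

Equivalently, the SRG lies in the disk with diameter $[\mu,L]$. This class contains the gradients of all $\mu$-strongly convex $L$-smooth functions, and $\mathcal D_{0,1/\beta}$ is the class of $\beta$-cocoercive operators.

For $0<\mu<L$, put $\kappa=L/\mu$ and $\sigma=\frac{\sqrt\kappa-1}{\sqrt\kappa+1}$. We consider three settings.

| Setting | Class of $A$ | Class of $B$ | $\alpha$ | $\rho_1$ | $\rho_2$ |
|---|---|---|---|---|---|
| I | $\mathcal M_\mu\cap\mathcal L_L$ | $\mathcal M$ | $1/L$ | $\sqrt{\frac{\kappa-1}{\kappa+1}}$ | $1$ |
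| II | $\mathcal D_{\mu,L}$ | $\mathcal M$ | $1/\sqrt{\mu L}$ | $\sigma$ | $1$ |
| III | $\mathcal D_{\mu,L}$ | $\mathcal D_{\mu,L}$ | $1/\sqrt{\mu L}$ | $\sigma$ | $\sigma$ |

**Fact 1** (see [4, 5]). *In each setting, $R_A$ is $\rho_1$-Lipschitz and $R_B$ is $\rho_2$-Lipschitz. Hence PRS contracts by the factor $\rho=\rho_1\rho_2$.*

*Proof.* A reflected resolvent sends $x+\alpha a$ to $x-\alpha a$. It is therefore $r$-Lipschitz exactly when

$$2\alpha\langle\Delta x,\Delta a\rangle\ge\tfrac{1-r^2}{1+r^2}\big(\|\Delta x\|^2+\alpha^2\|\Delta a\|^2\big).$$

For the values in the table, the fraction equals $1/\kappa$, $2\sqrt\kappa/(\kappa+1)$, or $0$. The inequality then follows from the definition of the class. ∎

**Protocols.** Each player knows one operator, and the class parameters are public. The players write bits on a shared board. The bits written so far determine who writes next, or that the protocol has stopped. Each bit is an arbitrary measurable function of the board and the writer's input, and the output is a function of the final board. A randomized protocol may also use shared random coins.

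A *round* is a maximal run of bits by one player. Bits and rounds are counted in the worst case. When there are two players, we call them Alice and Bob.

**Concentration.** We use the following standard inequality.

**Fact 2** ([12, Theorem 5.17]). *Let $O$ be Haar distributed on $SO(n)$, and let $g$ be $\sqrt\lambda$-Lipschitz in the Frobenius norm. Then, for $x>0$,*

$$\mathbb P\big(g(O)\ge\mathbb Eg(O)+x\big)\le e^{-(n-2)x^2/(24\lambda)} .$$

## 2. Lower bound theory

Give Alice and Bob independent Haar matrices $U,V\in SO(m)$. Fix a public unit vector $v_0$ and a number $\rho\in(0,1)$. The players want to approximate the solution of

$$y=\sqrt{1-\rho^2}\,v_0+\rho VUy. \tag{2.1}$$

Starting from zero, $N$ steps of fixed-point iteration leave an error of $\rho^N\|y\|$. The following theorem says that no protocol does substantially better.

**Theorem 2.1.** *There is an absolute constant $c>0$ with the following property. Let $N\ge1$ be an integer, $K=1/(1-\rho)$, and $T=N+K$. Suppose that one of the following holds.*

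*(a) The protocol uses at most $cNm$ bits, in any number of rounds, where $T^8\le cm$ and $\log(2K)\le cN$.*

*(b) The protocol uses at most $2N-1$ rounds and at most $cm^2/T^4$ bits, where $T^4\le cm$.*

*Then, with probability at least $4/5$, the output $\hat y$ and the solution $y$ satisfy*

$$\|y\|^2\le 3/2\qquad\text{and}\qquad\|\hat y-y\|>\rho^N/3 .$$

By conditioning on its coins, we may assume that the protocol is deterministic. Define the chain

$$v_1=Uv_0,\quad v_2=Vv_1,\quad v_3=Uv_2,\quad\dots$$

Then $y=\sqrt{1-\rho^2}\sum_{n\ge0}\rho^nv_{2n}$. We show that the distant vectors of the chain cannot be predicted from the board.

Section 2.1 sets up the conditioning. Section 2.2 shows that one message advances the players' knowledge by only one step. Section 2.3 shows that a conversation of $m/1600$ bits, however interactive, advances it by only $O(1)$ steps on average. Section 2.4 proves the theorem.

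### 2.1. Histories

In the analysis we publish more than the protocol does. A *history* is a sequence of moves of three kinds:

- An *announcement*: a player publishes one bit that depends on that player's matrix and on the earlier moves.
- An *exposure*: a player publishes the exact image, under that player's matrix, of a vector determined by the earlier moves.
- A *coin toss*: a fresh independent random variable is published.

The earlier moves determine the next move, or termination, by a Borel rule. Our histories terminate almost surely. To expose a subspace means to expose a basis of it.

Given a history, let $E$ be the span of the vectors Alice has exposed. The matrices in $SO(m)$ that agree with her exposures form a coset of $SO(E^\perp)$. Let $\nu$ be the uniform probability measure on this coset. Let $X$ be the set of matrices in the coset that would have produced all her announcements. Alice's *weight* and *deficiency* are

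$$p=\nu(X),\qquad D=\log(1/p)\ge0 .$$

Define Bob's in the same way. The next two lemmas hold for either player.

**Lemma 2.2.** *Let $H$ be a history.*

*(i) Almost surely $p>0$. Given $H$, the matrices $U$ and $V$ are independent, and $U$ has density $\mathbf 1_X/p$ with respect to $\nu$.*

*(ii) If Alice next exposes a subspace $F$, her new weight is $p'=\nu(X\mid U|_F)$.*

*(iii) If $H$ is extended by moves that include at most $\ell$ announcements by Alice, her new weight and deficiency satisfy*

$$\mathbb E[p/p'\mid H]\le2^\ell,\qquad \mathbb E[D'-D\mid H]\le\ell .$$

*Proof.* We use induction on the moves. A coin toss changes nothing. A move by Alice conditions on a function of $U$, so it preserves independence and the law of $V$.

An announcement splits $X$ into two sets, each selected with probability $p'/p$. Thus (i) persists and $\mathbb E[p/p']\le2$.

For an exposure, invariance shows that $\nu$ conditioned on $U|_F$ is uniform on the smaller coset. This gives (ii). By Bayes' rule, (i) persists, and $U|_F$ has density $p'/p$ with respect to its law under $\nu$. Hence $\mathbb E[p/p']\le1$.

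It follows that $2^{-n}/p$ is a nonnegative supermartingale, where $n$ counts Alice's announcements. Optional stopping and Jensen's inequality give (iii). ∎

From now on, $m\ge8$, and $k$ is an integer with $1\le k\le m/2$.

**Lemma 2.3.** *Fix a coset as above with $\dim E\le m/2$. Let $h\ge0$, and let $0\le f\le e^h$ satisfy $\int f\,d\nu\le1$. Let $(u,W)$ be a random pair, where $W$ is a subspace of dimension at most $k$, and*

$$u\in E^\perp,\qquad\|u\|\le1,\qquad\|\mathbb E\,uu^\top\|\le\lambda\le1 .$$

*Then*

$$\int f(U)\,\mathbb E_{u,W}\|P_WUu\|^2\,d\nu(U)\le\frac{200(k+\lambda h)}m .$$

*Proof.* We may assume $\lambda>0$. The function $g(U)=(\mathbb E_{u,W}\|P_WUu\|^2)^{1/2}$ is a seminorm bounded by $\sqrt\lambda\,\|U\|_F$, so it is $\sqrt\lambda$-Lipschitz. Under $\nu$, the vector $Uu$ is uniform on a sphere in a space of dimension at least $m/2$. Therefore $\int g^2d\nu\le2k/m$.

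Put $\xi=(g-\sqrt{2k/m})_+^2$. Fact 2 gives $\nu(\xi>x)\le e^{-mx/(96\lambda)}$, and so

$$\int f\xi\,d\nu\le\int_0^\infty\min\{1,e^{h-mx/(96\lambda)}\}\,dx=\frac{96\lambda(h+1)}m .$$

The claim follows from $g^2\le4k/m+2\xi$. ∎

For $t\ge1$, let $H^t$ be the history $H$ followed by the exposures that publish $v_1,\dots,v_{t-1}$. Define the *predictability* of $v_t$ by

$$a_t(H)=\max_W\;\mathbb E\|P_Wv_t\|^2\in[0,1],$$

where $W$ ranges over subspaces of dimension at most $k$ that are determined by $H^t$. The maximum is attained by the $k$ leading eigenvectors of $\mathbb E[v_tv_t^\top\mid H^t]$. For the empty history, $a_1(\varnothing)=k/m$.

We also need a geometric inequality. For subspaces $E$ and $W$, put $W'=P_{(UE)^\perp}W$. Since $W\subseteq UE\oplus W'$, we have

$$\|P_WUv\|^2\le\|P_Ev\|^2+\|P_{W'}UP_{E^\perp}v\|^2 . \tag{2.2}$$

### 2.2. The effect of one message

A *turn* following $H$ is a possibly empty sequence of coin tosses and moves by a single player, who is determined by $H$.

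**Lemma 2.4.** *Let $t$ and $q$ be integers with $1\le t\le q\le k/2$, and let $H'$ extend $H$ by one turn. Suppose that the player whose matrix maps $v_t$ to $v_{t+1}$ makes no exposures and at most $\ell$ announcements in $H'$. Then*

$$a_{t+1}(H')\le a_t(H)+\frac{200(k+\ell/q)}m .$$

*Proof.* By symmetry, suppose $v_t=Vv_{t-1}$ and $v_{t+1}=Uv_t$. Put $\Sigma=\mathbb E[v_tv_t^\top\mid H^t]$. Let $E$ be spanned by the $q$ leading eigenvectors of $\Sigma$ and the vectors Alice exposes in $H^t$. Then $\dim E\le2q\le k$, so

$$\mathbb E\|P_Ev_t\|^2\le a_t(H).$$

Since $\operatorname{tr}\Sigma=1$, we also have $\|P_{E^\perp}\Sigma P_{E^\perp}\|\le1/q$.

Form a history $\tilde H$ as follows. Start with $H^t$, append the turn if it is Alice's, and then let Alice expose $E$. The conditional law of $V$ is the same given $\tilde H$ as given $H^t$. By Lemma 2.2(iii), Alice's deficiency in $\tilde H$ has expectation at most $\ell$.

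Let $W$ attain $a_{t+1}(H')$. Given $\tilde H$, the subspace $UE$ is fixed, and the pair $(v_t,W')$ depends only on $V$ and on fresh coins. This pair is therefore conditionally independent of $U$. Apply Lemma 2.3 to the last term of (2.2), with

$$u=P_{E^\perp}v_t,\qquad\lambda=1/q,\qquad f=\mathbf 1_X/p,\qquad h=D,$$

and take expectations. ∎

**Corollary 2.5.** *Let $\gamma\in(0,1)$ and $m\ge1600/\gamma^2$. Let $H$ be the board of a protocol with at most $r$ rounds and at most $(\gamma m/800)^2$ bits. Then, for a suitable $k$, we have $a_t(H)\le t\gamma$ for all $t>r$.*

*Proof.* Take $q=\lfloor\gamma m/800\rfloor$ and $k=2q$. Then $q\ge\gamma m/1600\ge1/\gamma$, so the claim is trivial for $t>q$. The error term of Lemma 2.4 is at most $\gamma$, and so is $a_1(\varnothing)$. For $t\le q$, apply the lemma to $t-r-1$ empty turns and then to the $r$ rounds. ∎

### 2.3. The effect of a short conversation

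Corollary 2.5 says nothing about protocols with many short messages. For these we prove the following bound.

**Proposition 2.6.** *There is an absolute constant $c_0>0$ with the following property. Let $\gamma\in(0,1)$, let $J\ge1$ be an integer with $J^2\le c_0\gamma^3m$, and put $s=\lfloor m/1600\rfloor$. For every protocol with at most $Js$ bits, there are a value of $k$ and a history $H$ containing the board such that*

$$a_{2n}(H)\le2^J(3/4)^{n-1}+2n\gamma\qquad\text{for all }n\ge1 .$$

Throughout this subsection, set

$$\eta=\gamma/1205,\qquad q=\lceil J/\eta\rceil,\qquad k=6q^2 .$$

If $c_0$ is small enough, then

$$k\le\eta m,\qquad Js\le\eta qm,\qquad s\ge2,\qquad(2/e)^s\le\eta . \tag{2.3}$$

Pad the protocol to exactly $Js$ bits and divide these into $J$ *blocks* of $s$ bits.

A short block may unlock a large amount of information that earlier blocks hold in coded form. We deal with this by having Alice release such information before the block begins.

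**Stable histories.** Let $G$ be a history that contains the first $j<J$ blocks. For even $t$ with $2\le t\le q$, the *$t$-continuation* of $G$ consists of three steps.

1. Run the next block. Call the resulting history $H$.
2. Publish $v_1,\dots,v_{t-1}$, which gives $H^t$. Let $E$ be Alice's exposed subspace, and put $\Sigma=\mathbb E[v_tv_t^\top\mid H^t]$.
3. Let Alice expose the span $F\subseteq E^\perp$ of the $q$ leading eigenvectors of the compression of $\Sigma$ to $E^\perp$. Ties are broken by a fixed Borel rule, and $F=E^\perp$ if $\dim E^\perp<q$.

Alice exposes at most $2q$ vectors in a continuation. The continuation *succeeds* if it multiplies her weight by at least $e^s$. We call $G$ *stable* if, for every such $t$, the conditional probability of success is at most $\eta$.

**Rehearsals.** If $G$ is not stable, take the least violating $t$ and perform the following *rehearsal*. A coin toss publishes a matrix $V'$ drawn from the conditional law of $V$. Alice privately computes the $t$-continuation of $G$ with $V'$ in place of $V$, and announces whether it succeeds. If it does, she announces its $s$ bits and makes her exposures from it. Bob takes no part.

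Let $H_0=\varnothing$. Obtain $G_j$ from $H_j$ by rehearsing until the history is stable. Obtain $H_{j+1}$ from $G_j$ by running the next block of the actual protocol. The rehearsals leading from $H_j$ to $G_j$ form a single turn by Alice.

**Lemma 2.7.** *The rehearsals terminate almost surely. Alice's deficiency in $G_j$ has expectation at most $js$. With probability at least $1-\eta$, her exposed subspace in $G_j$ has dimension at most $k-2q$.*

*Proof.* Given $G$, the pair $(U,V')$ has the same law as $(U,V)$. Each rehearsal therefore succeeds with conditional probability greater than $\eta$.

After a success, Alice's weight equals her weight at the end of the simulated continuation. Indeed, the two cosets coincide. Every matrix in that coset that is consistent with $G$ and with her simulated bits produces the same continuation against $V'$. The bit that announces success thus imposes no further restriction, and her deficiency falls by at least $s$.

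Let $\phi$ be the probability of success given $G$ and $V'$. A failure multiplies her weight by $1-\phi$. The expected change in her deficiency is therefore at most

$$-s\phi+(1-\phi)\log\tfrac1{1-\phi}\le-(s-1)\phi .$$

Let $\omega$ be the total number of successes so far. We have shown that $D+(s-1)\omega$ is a nonnegative supermartingale during the rehearsals. By Lemma 2.2(iii), each actual block raises its expectation by at most $s$.

The expected number of successes is consequently finite, and so is the expected number of rehearsals. By Fatou's lemma, in $G_j$ we have

$$\mathbb E[D+(s-1)\omega]\le js .$$

In particular, $\mathbb E\omega\le2J$. The exposed subspace has dimension at most $2q\omega$. By Markov's inequality, this exceeds $k-2q\ge4q^2$ with probability at most $J/q\le\eta$. ∎

**Lemma 2.8.** *For $j<J$ and even $t$ with $2\le t\le q$,*

$$a_{t+1}(H_{j+1})\le\tfrac12a_t(G_j)+\tfrac12a_t(H_{j+1})+\gamma .$$

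*Proof.* Write $G=G_j$ and $H=H_{j+1}$. Let $E$ and $F$ be as in the $t$-continuation of $G$. Let $p_0$, $p_1$, and $p_2$ be Alice's weights in $G$, in $H^t$, and after exposing $F$.

Stability gives $\mathbb P(p_2\ge e^sp_0)\le\eta$. Lemma 2.2(iii) and Markov's inequality give $\mathbb P(p_0\ge e^sp_1)\le(2/e)^s\le\eta$. Hence the event

$$\mathcal B=\{p_2>e^{2s}p_1\}$$

has probability at most $2\eta$.

Let $\mathcal E$ be the event that the dimension bound of Lemma 2.7 holds. It is determined by $G$, and it implies $\dim(E\oplus F)\le k$. Condition on a value of $H^t$ in $\mathcal E$, and decompose

$$v_t=P_Ev_t+u_1+u_2,\qquad u_1=P_Fv_t .$$

Put $o=\mathbb E[\|P_Ev_t\|^2\mid H^t]$ and $\lambda=\mathbb E[\|u_1\|^2\mid H^t]$.

Let $W$ attain $a_{t+1}(H)$. By (2.2),

$$\|P_Wv_{t+1}\|^2\le\|P_Ev_t\|^2+2\|P_{W'}Uu_1\|^2+2\|P_{W'}Uu_2\|^2 . \tag{2.4}$$

Given $H^t$, the triple $(u_1,u_2,W')$ is a function of $V$, and so it is independent of $U$.

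The second moment matrix of $u_2$ has norm at most $1/q$. Lemma 2.3 with $f=\mathbf 1_X/p_1$ gives

$$\mathbb E\big[\|P_{W'}Uu_2\|^2\mid H^t\big]\le\frac{200\big(k+q^{-1}\log(1/p_1)\big)}m .$$

For $u_1$, the function $\psi(U)=\mathbb E_{u_1,W'}\|P_{W'}Uu_1\|^2$ is at most $1$ and depends only on $U|_F$. By Lemma 2.2(ii), its conditional expectation is $\int\psi\,(p_2/p_1)\,d\nu$. Lemma 2.3 with $f=(p_2/p_1)\mathbf 1_{\mathcal B^c}$ and $h=2s$ gives

$$\mathbb E\big[\|P_{W'}Uu_1\|^2\mid H^t\big]\le\frac{200(k+2s\lambda)}m+\mathbb P(\mathcal B\mid H^t).$$

Insert both bounds into (2.4) and use $800s/m\le1/2$. This yields

$$\mathbb E\big[\|P_Wv_{t+1}\|^2\mid H^t\big]\le\frac o2+\frac{o+\lambda}2+\frac{800k}m+\frac{400\log(1/p_1)}{qm}+2\,\mathbb P(\mathcal B\mid H^t).$$

The subspace $E$ is determined by $G^t$, because the block contains no exposures. Hence $\mathbb E[o\,\mathbf 1_{\mathcal E}]\le a_t(G)$. The subspace $E\oplus F$ is determined by $H^t$, so $\mathbb E[(o+\lambda)\mathbf 1_{\mathcal E}]\le a_t(H)$. Lemmas 2.7 and 2.2(iii) give $\mathbb E\log(1/p_1)\le Js$.

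By (2.3), the last three terms and the complement of $\mathcal E$ together contribute at most $(800+400+4+1)\eta=\gamma$. ∎

*Proof of Proposition 2.6.* By (2.3), the error term of Lemma 2.4 with $\ell=Js$ is at most $\gamma$. Applying that lemma to empty turns gives $a_t(H_0)\le t\gamma$ for $t\le q+1$.

For even $t\le q$, the step from $v_{t-1}$ to $v_t$ is Bob's, and he makes no exposures in any $G_j$ or $H_j$. Lemma 2.4 therefore gives

$$a_t(G_j)\le a_{t-1}(H_j)+\gamma,\qquad a_t(H_j)\le a_{t-1}(H_j)+\gamma . \tag{2.5}$$

Combining (2.5) with Lemma 2.8, we obtain

$$a_{t+1}(H_{j+1})\le\tfrac12a_{t-1}(H_j)+\tfrac12a_{t-1}(H_{j+1})+2\gamma .$$

We claim that

$$a_{2i+1}(H_j)\le2^j(3/4)^i+(2i+1)\gamma\qquad\text{whenever }2i\le q .$$

This holds when $i=0$ or $j=0$. The recurrence propagates it, because $\frac12 2^j+\frac12 2^{j+1}=\frac34 2^{j+1}$.

Take $H=H_J$. For $2n\le q$, the proposition follows from the claim and (2.5). For $2n>q$ it is trivial, since then $2n\gamma\ge1$. ∎

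### 2.4. Proof of Theorem 2.1

We first control $\|y\|$. Lemma 2.4 with empty histories, $q=2n$, and $k=4n$ gives

$$\mathbb E\langle v_0,v_{2n}\rangle^2\le1600n^2/m$$

when $4n\le m/2$. For larger $n$ this bound is trivial. Since $VU$ is orthogonal,

$$\|y\|^2=1+2\sum_{n\ge1}\rho^n\langle v_0,v_{2n}\rangle .$$

Thus $\mathbb E\big|\|y\|^2-1\big|\le80K^2/\sqrt m\le1/20$ for small $c$. With probability at least $9/10$, we therefore have

$$1/2\le\|y\|^2\le3/2 . \tag{2.6}$$

Set $\gamma=1/(7200T^2)$. If $c$ is small enough, there is a history $H$ containing the board such that

$$a_{2n}(H)\le4n\gamma\qquad\text{for all }n\ge N . \tag{2.7}$$

In case (b), this follows from Corollary 2.5. In case (a), apply Proposition 2.6 with $J=\lfloor N/5\rfloor$. For $n\ge N$ we have $2^J(3/4)^{n-1}\le\frac43(0.87)^N$, and this is at most $\gamma$ because $\log(2K)\le cN$.

Now split the solution as $y=y_N+\rho^Nu$, where

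$$y_N=\sqrt{1-\rho^2}\sum_{n<N}\rho^nv_{2n},\qquad u=(VU)^Ny=\sqrt{1-\rho^2}\sum_{i\ge0}\rho^iv_{2N+2i}.$$

The subspace $W=\operatorname{span}\{\hat y-y_N\}$ is determined by $H^t$ for every $t\ge2N$. By (2.7), Jensen's inequality, and $1-\rho^2\le2/K$,

$$\mathbb E\|P_Wu\|\le\sqrt{2/K}\sum_{i\ge0}\rho^i\sqrt{4(N+i)\gamma}\le\sqrt{8KT\gamma}\le\frac1{30}.$$

Hence $\|P_Wu\|\le1/3$ with probability at least $9/10$. When this and (2.6) both hold, the identity $\|u\|=\|y\|$ gives

$$\|\hat y-y\|\ge\rho^N\operatorname{dist}(u,W)\ge\rho^N\big(2^{-1/2}-\tfrac13\big)>\rho^N/3 .\qquad∎$$

## 3. Communication complexity of splitting

Fix one of Settings I–III, and assume $\rho=\rho_1\rho_2\ge1/2$. A protocol has *accuracy* $\varepsilon$ if $\|\hat x-x^\star\|\le\varepsilon$ with probability at least $2/3$ on every instance whose solution satisfies

$$\|x^\star\|\le1,\qquad\alpha\|Ax^\star\|\le1 . \tag{3.1}$$

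Put

$$K=\frac1{1-\rho},\qquad\Lambda=K\log(1/\varepsilon).$$

Then $K=\Theta(\kappa)$ in Setting I, and $K=\Theta(\sqrt\kappa)$ in Settings II and III. In each theorem below, $c>0$ is a sufficiently small absolute constant.

**Theorem 3.1.** *Let $\varepsilon\le c$ and $\Lambda^8\le cd$. The least number of bits used by a protocol with accuracy $\varepsilon$ is*

$$\Theta\!\left(\frac{d\log(1/\varepsilon)}{1-\rho}\right).$$

*The upper bound is attained by a deterministic protocol. In Setting III, the lower bound holds even when $A$ and $B$ are gradients of quadratic functions.*

**Theorem 3.2.** *Let $\varepsilon\le c$ and $\Lambda^4\le cd$. A protocol with accuracy $\varepsilon$ and at most $cd^2/\Lambda^4$ bits needs at least*

$$2\left\lfloor\frac{\log(1/(6\varepsilon))}{\log(1/\rho)}\right\rfloor$$

*rounds. In Setting III this again holds for quadratic functions. PRS with rounded messages attains accuracy $\varepsilon$ in*

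$$2\left\lceil\frac{\log(4/\varepsilon)}{\log(1/\rho)}\right\rceil+1$$

*rounds of $O(d\log(K/\varepsilon))$ bits each.*

The third theorem concerns the problem $0\in Ax+Bx+Cx$ with three players. Let $0<\mu\le\min\{L,1/\beta\}$. Assume that $A$ is monotone and $L$-Lipschitz, $B$ is maximal monotone, and $C$ is $\beta$-cocoercive. Assume also that one specified operator among the three is $\mu$-strongly monotone. Up to exchanging $A$ and $B$, these are the assumptions of [9, Theorems 3.1–3.3]. In place of (3.1), we require $\|x^\star\|\le1$ and $\|Ax^\star\|,\|Cx^\star\|\le L+1/\beta$.

**Theorem 3.3.** *Put*

$$\chi=\frac L\mu+\frac1{\sqrt{\mu\beta}} .$$

*Suppose that $\chi\ge10$, $\varepsilon\le c/\chi$, and $(\chi\log(1/\varepsilon))^8\le cd$. The least number of bits used by a three-player protocol with accuracy $\varepsilon$ is $\Theta(d\chi\log(1/\varepsilon))$.*

### 3.1. Proofs of Theorems 3.1, 3.2, and 3.3

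We start with two lemmas. The first embeds (2.1) in each setting. The second shows that a constant number of bits per coordinate per iteration is enough.

**Lemma 3.4.** *Let $m=\lfloor d/2\rfloor$. In each setting there are admissible operators $A=A(U)$ and $B=B(V)$ such that the first $m$ coordinates of $x^\star$ equal $y/2$, where $y$ solves (2.1). Condition (3.1) holds whenever $\|y\|^2\le2$. In Setting III, both operators are gradients of quadratic functions.*

*Proof.* If $d$ is odd, let both operators multiply the last coordinate by $\mu$. We may therefore assume $d=2m$. Put

$$Q_1=\begin{pmatrix}0&\pm U^\top\\U&0\end{pmatrix},\qquad Q_2=\begin{pmatrix}0&V\\V^\top&0\end{pmatrix},$$

with the minus sign in Setting I only. Every nonexpansive map $R$ is the reflected resolvent of the maximal monotone operator with graph $\{(\frac{w+Rw}2,\frac{w-Rw}{2\alpha})\}$. Define $A$ and $B$ by

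$$R_Aw=\rho_1Q_1w,\qquad R_Bw=\rho_2Q_2w+\big(\sqrt{1-\rho^2}\,v_0,\;0\big).$$

When $\rho_i<1$, the corresponding operator is affine, with linear part

$$\alpha^{-1}(I-\rho_iQ_i)(I+\rho_iQ_i)^{-1}.$$

If $\rho_i=\sigma$ and $Q_i$ is symmetric, this matrix is symmetric with eigenvalues $\mu$ and $L$. In Setting I, we have $Q_1^\top=-Q_1$ and $Q_1^2=-I$. Then $\alpha A$ is orthogonal, with symmetric part $\frac{1-\rho_1^2}{1+\rho_1^2}I=\kappa^{-1}I$, so $A\in\mathcal M_\mu\cap\mathcal L_L$. The operators are thus admissible.

Let $w_1=(y,0)$ and $w_2=(0,\rho_1Uy)$. Then $R_Aw_1=w_2$ and $R_Bw_2=w_1$. Consequently,

$$x^\star=\tfrac12(w_1+w_2),\qquad\alpha Ax^\star=\tfrac12(w_1-w_2).$$

Both vectors have squared norm at most $\|y\|^2/2$. ∎

**Lemma 3.5.** *Let $\rho\in(0,1)$ and $K=1/(1-\rho)$. Let $\mathcal T$ be a $\sqrt\rho$-Lipschitz map on a product of at most four copies of $\mathbb R^d$, whose fixed point satisfies $\|w^\star\|\le1$. Suppose that each component of $\mathcal T$ is known to some player. For $\varepsilon\le1/2$, a deterministic protocol finds $w^\star$ to within $\varepsilon$ using*

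$$O\big((d+\log\log(4K/\varepsilon))\,K\log(1/\varepsilon)\big)$$

*bits.*

*Proof.* Put $\zeta^2=\varepsilon^2/(512K)$. For each radius $2^{1-i}\ge\zeta$ with $i\ge0$, take a net of the ball of that radius whose mesh is one twelfth of the radius. Each net needs at most $25^d$ points. Together with $0$, the nets give a quantizer $\mathcal Q$ that uses $O(d+\log\log(4K/\varepsilon))$ bits and satisfies

$$\|\mathcal Q(u)-u\|\le\max\{\|u\|/6,\zeta\}\qquad\text{for }\|u\|\le2 .$$

Each component of a vector $w$ is stored exactly by the player who knows that component of $\mathcal T$. An estimate $\hat w$ is public. Starting from $w=\hat w=0$ and applying $\mathcal Q$ to each component, iterate

$$r=\mathcal T\hat w-\hat w,\qquad w^+=w+\tfrac12r,\qquad\hat w^+=\hat w+\mathcal Q(w^+-\hat w).$$

Put $z=w-w^\star$ and $e=\hat w-w$. The Lipschitz bound gives

$$2\langle r,z+e\rangle\le-K^{-1}\|z+e\|^2-\|r\|^2 .$$

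Using $\|z+e\|^2\ge\frac12\|z\|^2-\|e\|^2$ and $|\langle r,e\rangle|\le\frac18\|r\|^2+2\|e\|^2$, we get

$$\|z^+\|^2\le\big(1-\tfrac1{4K}\big)\|z\|^2-\tfrac18\|r\|^2+\tfrac52\|e\|^2 .$$

Let $\Phi=\|z\|^2+8\|e\|^2$. If $\Phi\le1$, the vector $w^+-\hat w=r/2-e$ has norm less than $2$, and hence

$$8\|e^+\|^2\le\tfrac19\|r\|^2+\tfrac49\|e\|^2+32\zeta^2 .$$

Adding the last two inequalities gives

$$\Phi^+\le\big(1-\tfrac1{4K}\big)\Phi+\tfrac1{4K}\cdot\tfrac{\varepsilon^2}4 .$$

Thus $\Phi\le1$ throughout. After $\lceil4K\log(4/\varepsilon^2)\rceil$ iterations, $\|\hat w-w^\star\|^2\le2\Phi\le\varepsilon^2$. ∎

*Proof of the lower bounds in Theorems 3.1 and 3.2.* Let

$$N=\left\lfloor\frac{\log(1/(6\varepsilon))}{\log(1/\rho)}\right\rfloor .$$

Since $\rho\ge1/2$, we have $1/K\le\log(1/\rho)\le2/K$. For small $\varepsilon$, it follows that $\Lambda/4\le N\le\Lambda$ and $N+K\le2\Lambda$. The conditions on $N$ and $m$ in the relevant part of Theorem 2.1 therefore hold.

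Run the protocol on the instance of Lemma 3.4, and let $\hat y$ be twice the first $m$ coordinates of $\hat x$. Suppose the protocol stays within the budget of part (a) or part (b) of Theorem 2.1. Then, with probability at least $4/5$, the instance satisfies (3.1) and

$$\|\hat x-x^\star\|>\rho^N/6\ge\varepsilon .$$

For a protocol with accuracy $\varepsilon$, this event has probability at most $1/3$. Part (a) thus gives the bound on bits, and part (b) gives the bound on rounds. ∎

*Proof of the upper bounds in Theorems 3.1 and 3.2.* By Fact 1, the map

$$\mathcal T(w_1,w_2)=(R_Bw_2,\;R_Aw_1)$$

is $\sqrt\rho$-Lipschitz for the norm $(\rho_1\|w_1\|^2+\rho_2\|w_2\|^2)^{1/2}$, whose weights lie in $[1/2,1]$. Its fixed point has components $x^\star\pm\alpha Ax^\star$. These have norm at most $2$, and their average is $x^\star$. After rescaling, Lemma 3.5 gives a protocol with $O(d\Lambda)$ bits.

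For Theorem 3.2, start from $w_1=0$ and apply $R_A$ and $R_B$ alternately. Round each result to within $\varepsilon/(6K)$, using a net of the ball of radius $5$. After $2n+1$ messages, each of the last two iterates is within $2\rho^n+\varepsilon/2$ of the corresponding component of the fixed point. Output their average. ∎

*Proof of Theorem 3.3.* For the lower bound, note that one of the two terms of $\chi$ is at least $\chi/2$. If it is $L/\mu$, take an instance $(A',B')$ of Setting I and form the triple $(A',B',0)$. Otherwise, take an instance of Setting II with $A'\in\mathcal D_{\mu,1/\beta}$ and form $(0,B',A')$.

In either case, subtract $\mu I$ from $A'$ and add it to the operator that must be strongly monotone. The resulting triple is admissible, meets the normalization, and has the same solution. One of its operators is public, so two players can simulate any protocol for it. Since $\rho\ge1/2$ and $K=\Theta(\chi)$, Theorem 3.1 applies.

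For the upper bound, subtract $\frac\mu2I$ from the strongly monotone operator. This does not increase $\|\Delta a\|$, and it reduces $\langle\Delta x,\Delta a\rangle$ by at most half. Then add $\frac\mu4I$ to both $A$ and $C$. The sum is unchanged, and now

$$A\in\mathcal M_{\mu/4}\cap\mathcal L_{2L},\qquad B\in\mathcal M,\qquad C\in\mathcal D_{\mu/4,\,3/\beta}.$$

Let $\alpha_1$ and $\alpha_2$ be the stepsizes of Settings I and II for $A$ and $C$. Give $\mathbb R^d\times\mathbb R^d$ the squared norm $\sum_i\|w_i\|^2/\alpha_i$. By Fact 1, the map $R=(R_A,R_C)$ is a $\rho$-contraction for some $\rho\ge1/2$ with $K=O(\chi)$.

The owner of $B$ can compute

$$R'(w)=(2x-w_1,\;2x-w_2),\qquad\text{where}\quad0\in Bx+\sum_i\frac{x-w_i}{\alpha_i}.$$

This map is nonexpansive, because monotonicity of $B$ gives

$$\|\Delta R'\|^2-\|\Delta w\|^2=4\Big\langle\Delta x,\sum_i\frac{\Delta x-\Delta w_i}{\alpha_i}\Big\rangle\le0 .$$

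As before, the map $(w,w')\mapsto(R'w',Rw)$ is $\sqrt\rho$-Lipschitz for the squared norm $\rho\|w\|^2+\|w'\|^2$. Its fixed point consists of the two pairs

$$(x^\star\pm\alpha_1Ax^\star,\;x^\star\pm\alpha_2Cx^\star).$$

The norms of these vectors and the ratios of the weights are at most $\chi^{O(1)}$. Since $\varepsilon\le1/\chi$, Lemma 3.5 gives $O(d\chi\log(1/\varepsilon))$ bits after rescaling. ∎

### 3.2. Comparison to prior bounds

In Setting III, Theorem 3.1 multiplies the unrestricted lower bounds of [20, 8] by $\sqrt\kappa$, and no further improvement in order is possible. Theorem 3.2 removes the span condition from the $\sqrt\kappa\log(1/\varepsilon)$ round bound of [1] and identifies its leading constant.

Some condition on the dimension is necessary in both theorems. When $A$ is affine, Alice can send its matrix and Bob can return the solution. This takes two rounds and, up to logarithmic factors, $d^2$ bits. In particular, the power $d^2$ in Theorem 3.2 cannot be raised.

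For three operators, take the stepsize $\min\{1/L,\beta\}$ and averaging parameter $1$ in [9, Theorems 3.1–3.3]. The resulting factors show that DYS needs

$$O\Big(\Big(\frac L\mu+\frac1{\mu\beta}\Big)\log\frac1\varepsilon\Big)$$

iterations. When $\beta L\ge1$, this is $O(\chi\log(1/\varepsilon))$. By Theorem 3.3, every protocol must then spend $\Omega(d)$ bits for each iteration in this count. When $\beta L$ is small, our protocol uses the resolvent of $C$ and replaces $1/(\mu\beta)$ by its square root, which is optimal.

## 4. Least squares with limited memory

Consider an algorithm that minimizes $\sum_i(\langle a_i,x\rangle-b_i)^2$ by making passes over the rows $(a_i,b_i)$ in a fixed order. It keeps at most $S$ bits between rows, and its output depends only on its final memory. Its computation is otherwise unrestricted and may be randomized.

**Corollary 4.1.** *Let $\kappa\ge36$ and $\rho=\sigma^2$, and let $c,\varepsilon,\Lambda,d$ be as in Theorem 3.2. Suppose that the algorithm achieves $\|\hat x-x^\star\|\le\varepsilon$ with probability at least $2/3$ on all problems with $2d$ rows, $\|x^\star\|\le1$, and a Hessian of condition number at most $\kappa$. If $S\le cd^2/(2\Lambda^5)$, then the number of passes is at least*

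$$\left\lfloor\frac{\log(1/(6\varepsilon))}{2\log(1/\sigma)}\right\rfloor=\Omega\big(\sqrt\kappa\log(1/\varepsilon)\big).$$

*Proof.* Up to an additive constant, each of the two quadratic functions in Setting III is a sum of $d$ squares of affine functions. List Alice's rows before Bob's.

The players simulate $n$ passes by exchanging the memory, which takes $2n$ rounds and $2nS$ bits. If $n$ is below the stated bound, then $n\le\Lambda$, so $2nS\le cd^2/\Lambda^4$. This contradicts Theorem 3.2. ∎

The number of passes made by the conjugate gradient method is therefore optimal, up to a constant factor, among all algorithms with this much memory.

## 5. Conclusion

We determined the communication complexity of strongly monotone two- and three-operator problems in high dimension, with no restriction on the form of the algorithm. For the classes considered, the contraction factors of splitting methods give the order of the necessary number of bits. For two operators they also give the exact rate per round, unless the communication is quadratic in the dimension.

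We have not optimized the powers of $\Lambda$. In particular, Theorem 3.1 requires $d\gtrsim\Lambda^8$, while sending an entire matrix becomes competitive only near $d\approx\Lambda$. The range between these dimensions remains open, as does the dependence on the number of players.
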